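\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{definition}{{\bf Definition}}
\newtheorem*{remark}{{\bf Remark}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{{\rm d}}
\newcommand{\zb}{{\bar z}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Abelian Vortices in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gibbs measure of a gas of $N$ abelian vortices on a compact surface of area $A$ is the normalized $L^2$-volume of the vortex moduli space. We let the surface grow, with $N/A$ tending to any positive density below the Bradlow bound. We first prove that the vortex positions converge to a point process on the plane that does not depend on the genus or the shape of the surface. We then prove that its correlations are smooth in the density and decay exponentially, at a rate independent of the density. In particular the gas never crystallizes. Finally we show that, as the density approaches the Bradlow bound, the process converges to the zeros of the Gaussian entire function. The proofs rest on a formula for the local statistics of smooth vortices in terms of vortices with parabolic singularities.
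\end{abstract}

\maketitle

\section{Introduction}

Consider a closed Riemann surface $X$ of genus $g$, with an area form $\omega$ of total area $A$. An abelian vortex on $X$ is a hermitian holomorphic line bundle $(L,h)$ with a nonzero holomorphic section $\phi$ such that $F_h=\frac i2(|\phi|_h^2-1)\,\omega$. If $D=z_1+\dots+z_N$ is the divisor of $\phi$, the equation says that $u=\log|\phi|_h^2$ satisfies
\begin{equation}\label{taubes}
\Delta u=(e^u-1)\,\omega+4\pi\delta_D ,\qquad \Delta=\dd*\dd .
\end{equation}
When the \emph{free area} $a=A-4\pi N$ is positive, each $D$ carries exactly one solution \cite{Brad}. The moduli space is then ${\rm Sym}^N(X)$, and the kinetic energy of the fields gives it a K\"ahler metric $G$, the $L^2$-metric \cite{Sam}.

Slow vortices move along geodesics of $G$. Their equilibrium distribution, at any temperature, is therefore the normalized volume measure of $G$. This is the vortex gas of Manton \cite{Ma}. Although $G$ is not known explicitly, its total volume is \cite{Ma,SM,MN}. It equals
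\begin{equation}\label{Z}
Z_g(N,a)=\sum_{i=0}^{\min(g,N)}\binom gi(4\pi)^i\frac{a^{N-i}}{(N-i)!},
\end{equation}
the coefficient of $p^N$ in $e^{ap}(1+4\pi p)^g$. We set $Z_g(N,a)=0$ for $N<0$. As $A\to\infty$ with $N/A\to n\in(0,1/4\pi)$, the ratio of pressure to temperature tends to
\begin{equation}\label{pressure}
p=\frac{n}{1-4\pi n}.
\end{equation}
Baptista and Biswas \cite{BB} extended \eqref{Z} to singular surfaces and parabolic bundles. They found that a parabolic point of weight $\alpha$ reduces the free area by $4\pi\alpha$.

These formulae give the total mass of the Gibbs measure, but they do not say how the vortices are arranged. Shah and Manton \cite{SM} expected the behaviour of the particles in the limit to be independent of the topology of $X$, and noted that this was unproved. They checked it for the free energy of the sphere and the torus, and observed that this free energy is smooth in $n$. That leaves open whether the gas has an infinite-volume state, whether the state is unique, and whether it has long-range order. Later work has computed the partition function in an axial potential \cite{Ro} and related it to a gas of hard rods \cite{EFN}. We know of no result on these three questions at any positive density.

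There are two difficulties. The Gibbs weight $\det G$ is defined through a nonlinear equation and does not come from a pair potential. Also, in a dense gas $|\phi|^2$ is small, so the linearization of \eqref{taubes} screens poorly.

In this article we answer the three questions for all $n\in(0,1/4\pi)$. More precisely, we construct a point process $\PP_n$ on $\CC$ that is the limit of the gas on large spheres, on large flat tori, and on dilations of any smooth compact surface. Local observables at distance $L$ have covariance $O(e^{-\gamma L})$ for every $\gamma<1/2$, whatever the density, and their expectations are smooth in $n$. As $n\to1/4\pi$ the process tends to the zero set of the Gaussian entire function. So no lattice forms even at close packing.

Singular vortices are essential to the argument. We cut $X$ along a circle of radius $R$ and insert a long cylinder of zero area. By Moser's method \cite{Mo}, the resulting change in the Gibbs measure is a flow of the vortices. Flows of this kind come from the symplectic connection on families of vortex moduli spaces \cite{Sal,Pe,Us}. The point here is that the velocity is governed by an operator whose spectral gap is uniform over all configurations. An estimate of Agmon type \cite{Ag} then shows that vortices near the centre of the disc hardly move. When the cylinder becomes infinitely long the surface splits in two. A vortex may be left in the cylinder, and its flux is then shared between two parabolic points, of weights $\alpha$ and $1-\alpha$. The volume formula of \cite{BB} shows that these configurations, and those with an empty cylinder, account for the whole measure.

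The article is organized as follows. Section 2 states the results. Section 3 contains the facts about the $L^2$-metric that we need. Section 4 estimates the effect of inserting the cylinder, and Section 5 identifies the limit. In Section 6 we construct $\PP_n$ and prove the decay of correlations. Section 7 treats the approach to the Bradlow bound.

To illustrate the outcome, give the Riemann sphere the area form that is Euclidean on $|z|<R$ and zero elsewhere. Let ${\rm vol}_{k,\alpha}$ be the $L^2$-volume measure of $k$ vortices on this sphere, with parabolic weight $\alpha$ at infinity, and put $\sigma_{k,\alpha}=\pi R^2-4\pi(k+\alpha)$. The expectation of a local observable $F$ in the infinite gas is
\[
\sum_{k}p^k\Big(e^{-p\sigma_{k,0}}\!\int F\,\dd{\rm vol}_{k,0}+4\pi p\int_0^1 e^{-p\sigma_{k,\alpha}}\!\int F\,\dd{\rm vol}_{k,\alpha}\,\dd\alpha\Big)+O(e^{-\mu R})
\]
for every $\mu<1$, where terms with $\sigma_{k,\alpha}\le0$ are omitted.

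\section{Local statistics of the vortex gas}

In a holomorphic coordinate $z=x+iy$ we write $\omega=\Omega\,\dd x\wedge\dd y$. In local formulae $\Delta$ is the flat Laplacian, and integrals are with respect to Lebesgue measure.

\begin{definition}
A \emph{thermodynamic sequence} of density $n\in(0,1/4\pi)$ consists of:
\begin{itemize}
\item closed surfaces $(X_i,\omega_i)$ of a fixed genus, with smooth metrics of Gauss curvature at least $-1/2$;
\item integers $N_i$ with $N_i/A_i\to n$;
\item holomorphic coordinates $z$ on open subsets of the $X_i$, whose images eventually contain each compact subset of $\CC$, and in which $\Omega_i\to1$ in $C^2$ on compact sets.
\end{itemize}
\end{definition}

The dilations $(X,\lambda^2\omega)$ of any smooth closed surface, viewed from any point, give examples as $\lambda\to\infty$. So do flat tori whose injectivity radius tends to infinity.

An \emph{observable of order $l$} is a function of the form
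\begin{equation}\label{obs}
F(D)=\sum_{r_1,\dots,r_l\ {\rm distinct}}f(z_{r_1},\dots,z_{r_l}),\qquad f\in C_c^\infty(\CC^l,\mathbb R).
\end{equation}
Its expectation is $\av F=\int f\rho_l$, where $\rho_l$ is the $l$-point correlation function. We write $F^y$ for the translate of $F$ by $y\in\CC$, and $\|\nabla f\|_1=\sum_i\int|\nabla_if|$. The numbers $p$ and $n$ are always related by \eqref{pressure}.

\begin{theorem}\label{main}
For every $n\in(0,1/4\pi)$ there is a point process $\PP_n$ on $\CC$, with expectation $\av{\,\cdot\,}_n$, that has the following properties.
\begin{enumerate}
\item[(i)] Along every thermodynamic sequence of density $n$, the vortex positions converge in law to $\PP_n$, and the expectations of all observables converge. The process has intensity $n$ and is invariant under translations and rotations. It satisfies $\rho_l\le(C_0p)^l$ for an absolute constant $C_0$.
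\item[(ii)] Given $\gamma<1/2$ and observables $F_1,\dots,F_m$, there is a constant $C$ such that, for all $y_1,\dots,y_m\in\CC$,
\[
\Big|\Big\langle\prod_jF_j^{y_j}\Big\rangle_n-\prod_j\av{F_j}_n\Big|\le C\exp\Big(-\gamma\min_{j\ne j'}|y_j-y_{j'}|\Big).
\]
\item[(iii)] For every observable $F$, the function $n\mapsto\av F_n$ is $C^\infty$.
\item[(iv)] As $n\to1/4\pi$, the process $\PP_n$ converges in law to the zero set of
\begin{equation}\label{gef}
\sum_{j\ge0}\xi_j\frac{(z/2)^j}{\sqrt{j!}},
\end{equation}
where the $\xi_j$ are independent standard complex Gaussians.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), the convolution of $\rho_2-n^2$ with any two test functions decays exponentially. The structure factor is therefore a real-analytic function, and there are no Bragg peaks. The constant $C$ in (ii) depends on $n$, but the rate does not. We do not claim that $1/2$ is the best rate.
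\end{remark}

Theorem \ref{main} will follow from a statement about a single surface. A \emph{$\delta$-flat disc of radius $R$} in $X$ is an open set, with a holomorphic coordinate $z$ onto $\{|z|<R+1\}$, such that $\|\log\Omega\|_{C^2}\le\delta$. Its \emph{cap} $S$ is the Riemann sphere with the area form that equals $\omega$ on $|z|<R$ and vanishes elsewhere. Let $A_S$ be the area of the cap. A \emph{state} of $S$ is one of the following, and has two numbers $\kappa$ and $\sigma$ attached to it.
\begin{itemize}
\item A \emph{regular state} is an effective divisor of degree $k\ge0$. Here $\kappa=k$ and $\sigma=A_S-4\pi k$.
\item A \emph{parabolic state} is such a divisor together with a weight $\alpha\in(0,1)$ at $\infty$. Here $\kappa=k+1$ and $\sigma=A_S-4\pi(k+\alpha)$.
\end{itemize}
Only states with $\sigma>0$ are allowed. Let ${\rm vol}_{k,\alpha}$ be the $L^2$-volume measure on ${\rm Sym}^k(S)$, as defined in Section 3. Let $\nu$ be the measure that equals ${\rm vol}_{k,0}$ on regular states and $4\pi\,\dd\alpha\,{\rm vol}_{k,\alpha}$ on parabolic states.

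\begin{theorem}\label{screen}
For each $\mu\in(0,1)$ there are positive constants $\delta,R_0,C$ with the following property. Let $X$ have a smooth metric of curvature at least $-1/2$, and let it contain $m$ disjoint $\delta$-flat discs of radius $R\ge R_0$, with caps $S_j$. Assume that $a>\sum_jA_{S_j}$. Let $F$ be given by \eqref{obs}, where $f$ is smooth on $X^l$ and is supported where each argument lies in one of the sets $|z|\le r_0$, with $r_0\le R-10$. Then
\begin{multline}\label{screen-eq}
\Big|\av F-\int F\,\frac{Z_g(N-\sum\kappa_j,\,a-\sum\sigma_j)}{Z_g(N,a)}\,\dd\nu_1\cdots\dd\nu_m\Big|\\
\le CmR\,e^{-\mu(R-r_0)}\Big(\frac{C_0N}{a}\Big)^l\|\nabla f\|_1 .
\end{multline}
\end{theorem}

Thus, up to an exponentially small error, the vortices well inside the discs see the rest of the surface only through $g$, $N$ and $A$.

\section{The $L^2$-metric and its variation}

Call $\omega$ \emph{admissible} if its density is bounded, measurable and non-negative. Let $P=\sum\alpha_ix_i$ be a parabolic divisor, with $\alpha_i\ge0$. Assume that the free area $a=A-4\pi(N+\sum\alpha_i)$ is positive. The vortex equation is now
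\begin{equation}\label{par}
\Delta u=(e^u-1)\,\omega+4\pi(\delta_D+\delta_P).
\end{equation}
Subtracting Green's functions of a fixed smooth metric turns it into a Kazdan--Warner equation \cite{KW}
\[
\Delta\hat u=K_1e^{\hat u}-K_2,
\]
with bounded coefficients, $K_1\ge0$, $\int K_1>0$ and $\int K_2=a$. This has a unique solution, the minimizer of a strictly convex coercive functional, and $\hat u\in W^{2,q}$ for all $q<\infty$.

The linearization is invertible. By the implicit function theorem, $\hat u\in C^0$ depends continuously on $\omega\in L^2$. For smooth $\omega$ and $P=0$, it is smooth jointly in the point of $X$, the vortex positions and any smooth parameters. Multiplying \eqref{par} by $\max(u,0)$ and integrating shows that $u\le0$.

Suppose that the $z_r$ are distinct and lie outside $P$. For a tangent vector $v=(v_r)$ the $L^2$-metric is
\begin{equation}\label{metric}
G(v,v)=\frac1\pi\min_\chi\int_X\big(4|\chi_\zb|^2+\Omega e^u|\chi|^2\big).
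\end{equation}
Here $\chi$ is a complex function, locally in $W^{1,2}$ away from $D$, such that $\chi-v_r/(z-z_r)\in W^{1,2}$ near $z_r$. The derivative $\chi_\zb$ is taken away from the poles. Indeed, the pairs $(\dot\phi,\dot A^{0,1})=(-\chi\phi,\bar\partial\chi)$ are the deformations that keep $\phi$ holomorphic and move its zeros with velocity $v$. They differ by complex gauge transformations, and the minimum selects the horizontal one. The normalization is that of \cite{Sam,MN}.

The volume measure is the image of $\det G/N!$ on $X^N$. We write $G^{r\bar s}$ for the inverse of the matrix $G_{r\bar s}$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $\Omega\le M$ on the coordinate disc $|z-z_r|\le1$, then $G_{r\bar r}\le C(M)$.
\item[(b)] If admissible forms with uniformly bounded densities converge to $\omega$ in $L^2$, then $\det G$ converges in $L^1(X^N)$.
\item[(c)] The total volume is $Z_g(N,a)$.
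\end{enumerate}
\end{lemma}

\begin{proof}
The function $u-\log|z-z_r|^2+M|z-z_r|^2/4$ is subharmonic on the disc and is at most $M/4$ on its boundary. Hence $e^u\le e^{M/4}|z-z_r|^2$. Taking for $\chi$ a cut-off of $1/(z-z_r)$ proves (a).

Write $\chi=\chi_0+\psi$, with $\chi_0$ fixed and $\psi\in W^{1,2}(X)$. Then \eqref{metric} minimizes a coercive quadratic functional of $\psi$ whose coefficients depend continuously on $\omega\in L^2$. So $G$ converges pointwise. Part (a) and Hadamard's inequality give dominated convergence, which proves (b).

For $P=0$, part (c) follows from \eqref{Z} by approximation. The general case is the formula of \cite{BB}. To obtain it for admissible forms we use Baptista's superposition rule \cite{Ba}. Let $u_P$ solve \eqref{par} with $D=0$. Then $u-u_P$ solves \eqref{taubes} for the admissible form $e^{u_P}\omega$, of area $A-4\pi\sum\alpha_i$. The weight $e^u\omega$ in \eqref{metric} is the same for the two problems.
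\end{proof}

From now on $C_0=\max(1,C(2))$.

\begin{lemma}\label{ruelle}
Let $P=0$. Let $f\ge0$ be a function on $X^l$, supported where $\Omega\le2$ on the unit coordinate disc about each argument. Then, for each $i\le l$,
\[
\Big\langle\sum_{r_1,\dots,r_l\ {\rm distinct}}f(z_{r_1},\dots,z_{r_l})\max\big(1,\sqrt{G^{r_i\bar r_i}}\,\big)\Big\rangle\le\Big(\frac{C_0N}a\Big)^l\int f .
\]
\end{lemma}

\begin{proof}
Put $I=\{r_1,\dots,r_l\}$, and let $d_I$ be the determinant of the $I\times I$ block of $G^{-1}$. The inverse of that block is a Schur complement in $G$, so its diagonal entries are at most $C_0$. Hadamard's inequality and Cramer's rule give $1\le C_0^ld_I$ and $G^{r_i\bar r_i}\le C_0^{l-1}d_I$. The maximum in the statement is thus at most $C_0^ld_I$.

By Jacobi's identity, $d_I\det G$ is the determinant of the complementary block of $G$. That block is the metric for $N-l$ vortices with parabolic divisor $\sum_{r\in I}z_r$, and the free area of this problem is still $a$. By Lemma \ref{basic}(c),
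\[
\Big\langle\sum f\,d_I\Big\rangle=\frac{Z_g(N-l,a)}{Z_g(N,a)}\int f .
\]
Comparing the terms of \eqref{Z} shows that the ratio is at most $(N/a)^l$.
\end{proof}

We will mostly use the dual of \eqref{metric}. For a $(1,0)$-form $\beta=b\,\dd z$ of class $W^{1,4}$ put
\[
Q(\beta)=\int_X\Big(|b|^2+\frac{4|b_\zb|^2}{\Omega e^u}\Big).
\]
Where $\Omega=0$ we require that $b_\zb=0$, and the second term is read as zero.

\begin{lemma}\label{dual}
The covector $\zeta=\sum\zeta_r\,\dd z_r$ has norm given by
\[
4\pi|\zeta|^2=\min\{Q(\beta):\ b(z_r)=\zeta_r\ \text{for all } r\}.
\]
If $\zeta=G(\,\cdot\,,v)$ and $\chi$ is the minimizer for $v$, the minimizing form satisfies
\begin{equation}\label{opt}
b=-4\overline{\chi_\zb},\qquad b_\zb=-\Omega e^u\bar\chi .
\end{equation}
\end{lemma}

\begin{proof}
For any $\beta$, and any $\chi'$ with residues $v'_r$, Stokes' theorem gives
\begin{equation}\label{pair}
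\pi\sum_rv'_r\,b(z_r)=-\int_X(\chi'_\zb\,b+\chi'\,b_\zb).
\end{equation}
The Cauchy--Schwarz inequality then gives $4\pi|\zeta|^2\le Q(\beta)$. Now define $b$ by the first formula in \eqref{opt}. The second is the Euler--Lagrange equation of \eqref{metric}. Its right side is bounded, so $b\in W^{1,4}$. For this form, \eqref{pair} reads $\sum v'_rb(z_r)=G(v',v)$, and $Q(\beta)=4\pi G(v,v)$.
\end{proof}

Let $\beta_r=b_r\,\dd z$ be the minimizing form for $\dd z_r$, so that $Q(\beta_r)=4\pi G^{r\bar r}$. If $\omega$ is smooth and $P=0$, then $b_r$ is smooth, and so is $b_r/(z-z_s)$ near $z_s$ for $s\ne r$. To see this, note from \eqref{opt} that $(b_r)_\zb$ is $z-z_s$ times a smooth function. So $b_r$ is $z-z_s$ times a smooth function, plus a holomorphic function that vanishes at $z_s$.

\begin{lemma}\label{transport}
Let $P=0$. Let $\omega_T$ be a smooth family of smooth non-negative forms of constant area. Suppose that at a given $T$ we have $\dot\Omega=-2\,{\rm Re}\,(Y\Omega)_z$ for a smooth vector field $Y\partial_z$. Then for every smooth real function $F$ on $X^N$,
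\[
\frac{\dd}{\dd T}\av F=\Big\langle2\,{\rm Re}\sum_rV^r\frac{\partial F}{\partial z_r}\Big\rangle,\qquad V^r=Y(z_r)+\frac1\pi\int_XY_\zb\,b_r\,u_z .
\]
\end{lemma}

\begin{proof}
First take an arbitrary smooth family. Put $\partial_v=\sum v_r\,\partial/\partial z_r$. Differentiating \eqref{taubes} shows that $\chi=-\partial_vu$ is the minimizer in \eqref{metric}. Let $H$ be the smooth function that equals $\partial_v\bar\partial_vu$ away from $D$. Then
\[
(\Delta-\Omega e^u)H=\Omega e^u|\chi|^2,\qquad(\Delta-\Omega e^u)\dot u=(e^u-1)\dot\Omega .
\]
Since $\chi$ is a minimizer and the operator is self-adjoint,
\[
\pi\dot G(v,v)=\int e^u|\chi|^2(\dot\Omega+\Omega\dot u)=\int\dot\Omega\,\big(e^u|\chi|^2+(e^u-1)H\big).
\]
Taking into account that $\partial_r\bar\partial_r\log|z-z_r|^2=\pi\delta_{z_r}$, this becomes
\begin{equation}\label{var}
\dot G_{r\bar s}=\dot\Omega(z_r)\,\delta_{rs}+\frac1\pi\,\partial_r\bar\partial_s\int_X\dot\Omega\,(e^u-u).
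\end{equation}
The integral is smooth on all of $X^N$, because $e^u$ is smooth and $u$ is a smooth function plus a sum of Green's functions. For positive $\omega$ the K\"ahler form of $G$ is smooth and closed on $X^N$. By \eqref{var}, the same holds for every smooth $\omega\ge0$.

For the family in the statement, define a smooth $(0,1)$-form $\Theta$ on $X^N$ by
\[
\Theta_{\bar s}=\bar\partial_s\Lambda-(Y\Omega)(z_s),\qquad\Lambda=-\frac1\pi\int_X(Y\Omega)_z\,(e^u-u).
\]
Then \eqref{var} says that $\dot G_{r\bar s}=\partial_r\Theta_{\bar s}+\overline{\partial_s\Theta_{\bar r}}$. Stokes' theorem on $X^N$ gives the formula for the derivative of $\av F$, with $V^r=-\sum_sG^{r\bar s}\Theta_{\bar s}$.

It remains to compute $V$. We have $\pi\bar\partial_v\Lambda=\int(Y\Omega)_z(e^u-1)\bar\chi$. When we integrate by parts, the poles of $\bar\chi$ contribute $\pi\sum(Y\Omega)(z_s)\bar v_s$, which cancels the second term of $\Theta$. With derivatives taken away from $D$, equations \eqref{taubes} and \eqref{opt} give
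\begin{align*}
\pi\sum_s\Theta_{\bar s}\bar v_s&=-\int Y\Omega\,\big(e^uu_z\bar\chi+(e^u-1)\overline{\chi_\zb}\big)=\int Y\,(b\,u_z)_\zb\\
&=-\int Y_\zb\,b\,u_z-\pi\sum_sY(z_s)\,b(z_s).
\end{align*}
The left side is $-\pi G(V,v)=-\pi\sum V^sb(z_s)$. Now take $b=b_r$.
\end{proof}

\section{Stretching the surface}

We work in the setting of Theorem \ref{screen}. Cut $X$ along each circle $|z|=R$ and insert a cylinder $[0,T]\times S^1$ with coordinate $w=t+i\theta$. It is attached by $z=Re^w$ on the inner side and by $z=Re^{w-T}$ on the outer side. Call the result $X^T$. Give it the area form that vanishes on the cylinders and equals $\omega$ elsewhere.

As a Riemann surface $X^T$ is just $X$. Under this identification the area in each disc $|z|<R$ has been pushed forward by $z\mapsto e^{-T}z$. We define $F$ on $X^T$ using the original coordinates of the inner discs, and write $\av F_T$ for its expectation.

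\begin{proposition}\label{stretch}
For suitable $\delta$, $R_0$ and $C$, the difference $|\av F_T-\av F_0|$ is bounded by the right side of \eqref{screen-eq} for all $T\ge0$.
\end{proposition}

Multiply $\omega$ by a smooth function with values in $[0,1]$ that vanishes near the circles and equals $1$ where $\big||z|-R\big|\ge\epsilon$, with $\epsilon<1/10$. By Lemma \ref{basic}(b) it is enough to prove the proposition for this form, uniformly in $\epsilon$. In the rest of the section $\Omega_T$ is the resulting smooth density on $X^T$, and constants depend only on $\mu$.

Let $z_r$ be a vortex in one of the inner discs, with $d:=R-|z_r|\ge10$. On each cylinder write $\beta_r=b_r\,\dd w$. The function $b_ru_w$ is holomorphic there, since $u$ is harmonic away from the vortices and $b_r$ vanishes at them. So
\[
J_r=\frac1{2\pi}\int_0^{2\pi}b_r\,u_w\,\dd\theta
\]
does not depend on $t$. The following bound holds for every configuration of distinct points.

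\begin{lemma}\label{neck}
On each cylinder,
\[
|J_r|\le CR\,e^{-\mu d}\min\big(T^{-1/2},T^{-5/4}\big)\sqrt{G^{r\bar r}} .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{stretch}]
Apply Lemma \ref{transport} to the vector field that equals $-z\partial_z$ on the inner discs, $-\psi(t)\partial_w$ on the cylinders and zero outside. Here $\psi$ decreases smoothly from $1$ to $0$. The term $Y(z_r)$ in $V^r$ cancels the dependence of $F$ on $T$ that comes from identifying $X^T$ with $X$. Since $Y_{\bar w}=-\psi'/2$, the remaining velocity of $z_r$ is the sum of the numbers $J_r$ over the $m$ cylinders. Lemmas \ref{neck} and \ref{ruelle} give
\[
\Big|\frac{\dd}{\dd T}\av F_T\Big|\le CmR\,e^{-\mu(R-r_0)}\min\big(T^{-1/2},T^{-5/4}\big)\Big(\frac{C_0N}a\Big)^l\|\nabla f\|_1 .
\]
The minimum is integrable over $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{neck}]
\emph{Step 1: the spectral gap.} Define a smooth positive area form on $X^T$, with density $\Omega'$, as follows. It is that of the flat metric $R^2|\dd w|^2$ on the cylinders and on the strips $\big||z|-R\big|\le1/2$. It is $\omega$ outside the strips $\big||z|-R\big|<1$. In between, we interpolate $\log\Omega'$ with a fixed cut-off in $|z|-R$. Then $\|\log\Omega'\|_{C^2}\le C(\delta+1/R)$ in the coordinate $z$. Put
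\[
q=(\Omega_T-\Delta\log\Omega')/\Omega' .
\]
Outside the $\delta$-flat discs, $q$ is one plus twice the curvature. Hence, with $\delta'=C(\delta+1/R)$ small:
\begin{itemize}
\item $\Omega_T\le(1+\delta')\,\Omega'$ and $q\ge0$ on all of $X^T$;
\item $q\ge1-\delta'$ at the points of the discs with $\big||z|-R\big|\ge1/10$.
\end{itemize}

Let $\beta$ be a smooth form such that $b/(z-z_s)$ is smooth near every vortex $z_s$. Then $\beta/\phi$ is a smooth section of $K_X\otimes L^{-1}$. With $\Phi=u+\log\Omega'$, the Bochner--Kodaira identity for this section is
\[
\int4|b_\zb|^2e^{-\Phi}=\int4|b_z-\Phi_zb|^2e^{-\Phi}-\int(\Delta\Phi)\,|b|^2e^{-\Phi},
\]
where $\Delta\Phi=e^u\Omega_T-q\Omega'$ is computed away from $D$. Therefore
\begin{multline}\label{gap}
\int4|b_z-\Phi_zb|^2e^{-\Phi}+\int q\,|b|^2e^{-u}\\
=\int\frac{\Omega_T}{\Omega'}|b|^2+\int4|b_\zb|^2e^{-\Phi}\le(1+\delta')\,Q(\beta).
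\end{multline}

The form $\beta_r$ does not vanish at $z_r$, so for it we modify the weight. Choose a smooth function, radial about $z_r$, with values in $[0,1/2]$, support in $|z-z_r|<4$ and integral $4\pi$. Let $\vartheta$ be the radial function, zero outside this disc, whose Laplacian is $4\pi\delta_{z_r}$ minus the chosen function. Then $\vartheta\le0$, and $\Phi-\vartheta$ is smooth at $z_r$. The same computation with $\Phi-\vartheta$ in place of $\Phi$ gives
\[
\int\big(q+\Delta\vartheta/\Omega'\big)\,|b_r|^2e^{\vartheta-u}\le(1+\delta')\,Q(\beta_r),
\]
with $\Delta\vartheta\ge-1/2$ computed away from $z_r$. The integrand is non-negative, so
\begin{equation}\label{annulus}
\int_{4\le|z-z_r|\le5}|b_r|^2e^{-u}\le2\,Q(\beta_r).
\end{equation}

\emph{Step 2: exponential decay.} Let $W$ be a smooth non-decreasing function of $|z-z_r|$ with these properties. It vanishes on $[0,4]$, is a fixed function on $[4,5]$, and equals $e^{\mu|z-z_r|}$ on $[5,d-3]$. It satisfies $|\nabla W|\le\mu W$ beyond $5$, and equals a constant $W_\infty\ge e^{\mu(d-3)}$ beyond $d-2$. Extend it by $W_\infty$ to the rest of $X^T$.

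The form $W^2\beta_r$ vanishes at all vortices, so it is $Q$-orthogonal to the minimizer $\beta_r$. Expanding this relation gives
\[
Q(W\beta_r)=\int_{4\le|z-z_r|\le d-2}\Omega^{-1}|\nabla W|^2\,|b_r|^2e^{-u}.
\]
Use \eqref{annulus} where $|z-z_r|\le5$, and \eqref{gap} for $W\beta_r$ on the rest. We get
\[
Q(W\beta_r)\le C\,Q(\beta_r)+\mu^2e^\delta\,\frac{1+\delta'}{1-\delta'}\,Q(W\beta_r).
\]
Fix $\delta$ and $R_0$ so that the last coefficient is at most $\mu$. Then
\begin{equation}\label{E}
E^2:=Q(W\beta_r)\le C\,G^{r\bar r}.
\end{equation}
Near a cylinder write $W\beta_r=b\,\dd w$, and put $J=W_\infty J_r$. By \eqref{E}, it remains to show that
\begin{equation}\label{goal}
|J|\le CRE\,\min\big(T^{-1/2},T^{-5/4}\big).
\end{equation}

\emph{Step 3: Fourier expansion.} On a neighbourhood of the closed cylinder $\Omega_T$ vanishes. So $e^u=|\varphi|^2$, where $\varphi$ is holomorphic with monodromy of modulus one. The quotient $\xi=b/\varphi$ is also holomorphic. Expand
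\[
\varphi=\sum_\lambda\varphi_\lambda e^{\lambda w},\qquad\xi=\sum_\lambda\xi_\lambda e^{-\lambda w},\qquad c_\lambda=\varphi_\lambda\xi_\lambda ,
\]
where $\lambda$ runs over a coset of $\mathbb Z$ in $\mathbb R$. Since $bu_w=\xi\varphi_w$, we have $J=\sum\lambda c_\lambda$.

On the strip $-2/(5R)\le t\le0$, in the coordinate $w$, we have $\Omega'=R^2$. The gradient of $|b|e^{-u/2}$ is at most $(|b_w-u_wb|+|b_{\bar w}|)e^{-u/2}$. By \eqref{gap} its squared $L^2$-norm on the strip is at most $CR^2E^2$. On the half $t\le-1/(5R)$ of the strip $q\ge1/2$, so the squared $L^2$-norm of $|b|e^{-u/2}$ there is at most $CE^2$. Integrating along $t$ and averaging over that half bounds the trace at $t=0$. The end $t=T$ is treated in the same way. Together with $u\le0$, Parseval's identity gives
\begin{equation}\label{ends}
\sum|\xi_\lambda|^2e^{-2\lambda t}\le CRE^2,\qquad\sum|\varphi_\lambda|^2e^{2\lambda t}\le1
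\end{equation}
for $t=0$ and $t=T$. By convexity these hold for all $t\in[0,T]$.

Suppose that $T\ge1$. Apply the Cauchy--Schwarz inequality to the two bounds in \eqref{ends}, taken at opposite ends. Note also that $\sum c_\lambda$ is the mean of $b$ over the cylinder. This gives
\[
\sum|c_\lambda|\,e^{|\lambda|T}\le C\sqrt R\,E,\qquad\Big|\sum c_\lambda\Big|\le E\,T^{-1/2}.
\]
The terms with $|\lambda|\ge1/2$ contribute at most $C\sqrt R\,Ee^{-T/4}$ to $\sum|c_\lambda|$ and to $\sum|\lambda c_\lambda|$. At most one $\lambda$ has $|\lambda|<1/2$, and for it
\[
|c_\lambda|\le C\sqrt R\,E\min\big(T^{-1/2},e^{-|\lambda|T}\big)\le C\sqrt R\,E\,T^{-1/4}e^{-|\lambda|T/2}.
\]
Since $|\lambda|e^{-|\lambda|T/2}\le1/T$, we obtain \eqref{goal}.

Suppose that $T\le1$. Integrate the identity
\[
\Delta e^u=e^u|\nabla u|^2+e^u(e^u-1)\,\Omega_T
\]
against a cut-off that equals $1$ on the cylinder and falls to zero across the two adjacent strips of unit width. These strips have area $O(R)$, so $\int|\varphi_w|^2\le CR$ on the cylinder. By \eqref{ends}, $\int|\xi|^2\le CTRE^2$ there. Hence $2\pi T|J|\le\int|\xi\varphi_w|\le CRE\sqrt T$, which is \eqref{goal}.
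\end{proof}

\section{Degeneration to parabolic vortices}

Theorem \ref{screen} follows from Proposition \ref{stretch} and the next result.

\begin{proposition}\label{limit}
As $T\to\infty$, the expectation $\av F_T$ tends to the integral in \eqref{screen-eq}.
\end{proposition}

We prove a lower bound for the limiting measure, and then show that this bound already has the full mass. Let $S_0$ be the surface $X$, with the area form that vanishes on the discs $|z|<R$ and equals $\omega$ elsewhere. A \emph{limit configuration} consists of:
\begin{itemize}
\item a state of each cap $S_1,\dots,S_m$;
\item an angle $\theta_j$ for each parabolic state;
\item an effective divisor of degree $N-\sum\kappa_j$ on $S_0$.
\end{itemize}
If the state of $S_j$ is parabolic, we give $S_0$ the weight $\alpha'_j=1-\alpha_j$ at the centre of the $j$-th disc. For a regular state put $\alpha_j=\alpha'_j=0$. The free area of $S_0$ is then $a-\sum\sigma_j$, which is positive. Let $u_j$ and $G_j$ be the solution of \eqref{par} and the $L^2$-metric for $S_j$, where $0\le j\le m$.

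Discarding a null set, assume that the vortices are distinct and avoid the circles $|z|=R$, the points $\infty$ of the caps and the centres in $S_0$. For large $T$ they define points of $X^T$, through $z=Re^w$ for the caps and $z=Re^{w-T}$ for $S_0$. For each parabolic state add a \emph{neck vortex} at
\[
w_j=(1-\alpha_j)\,T+i\theta_j .
\]
We obtain a divisor of degree $N$ on $X^T$. Let $u^T$ be its solution and $G^T$ the metric at it. In the next two lemmas the limit configuration is fixed, and constants may depend on it. Choose $\eta>0$ so small that the \emph{collars} $-\eta\le t\le0$ and $T\le t\le T+\eta$ lie in the $\delta$-flat discs and contain no vortices.

\begin{lemma}\label{glue}
On the support of the area form of $S_j$ we have $u^T-u_j=O(1/T)$ uniformly, for $0\le j\le m$.
\end{lemma}

\begin{proof}
On the $j$-th cylinder and its collars write
\[
u_j=-2\alpha_jt+c+\rho,\qquad u_0=-2\alpha_j'(T-t)+c'+\rho' .
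\]
Here $c,c'$ are constants, $\rho=O(e^{-t})$ for large $t$, and $\rho'=O(e^{t-T})$ for large $T-t$. The same bounds hold for derivatives. Put
\[
U=c+(c'-c)\,t/T+\rho+\rho'+\big[\log|1-e^{w-w_j}|^2-2\alpha_jt\big],
\]
where the bracket is omitted for a regular state. This solves the vortex equation exactly on the cylinder. On the outer collar the bracket equals $-2\alpha_j'(T-t)$, up to an exponentially small error. So in $C^2$ we have $U-u_j=O(1/T)$ on the inner collar and $U-u_0=O(1/T)$ on the outer one.

Patch $U$ to $u_j$ and $u_0$ with fixed cut-offs in the collars. The result, still called $U$, solves \eqref{taubes} up to an error that is $O(1/T)$ and supported in the collars. On the collars $\Omega e^U$ is bounded below. So, for large $C$, the functions $U\pm C/T$ are a supersolution and a subsolution. The comparison principle gives $|u^T-U|\le C/T$.
\end{proof}

\begin{lemma}\label{det}
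Use the coordinate $w/\sqrt T$ for each neck vortex, and fixed coordinates of the $S_j$ for the other vortices. If there are $m'$ neck vortices, then
\[
\liminf_{T\to\infty}\det G^T\ge2^{m'}\prod_{j=0}^m\det G_j .
\]
\end{lemma}

\begin{proof}
We construct trial forms for Lemma \ref{dual}. A minimizing form on a cap is holomorphic on $|z|>R$, including at $\infty$. So it is $O(e^{-t})\,\dd w$. Extend it along the whole cylinder and cut it off in the outer collar. A minimizing form on $S_0$ is holomorphic in the discs, so it is $O(e^{t-T})\,\dd w$. Extend it along the cylinders and cut it off in the inner collars. By Lemma \ref{glue}, in both cases the value of $Q$ on $X^T$ tends to its value on $S_j$.

For a neck vortex take $T^{-1/2}\dd w$, cut off in both collars. For this form $Q=2\pi+O(1/T)$.

Regard each $S_j$ and each neck vortex as one piece. The $Q$-inner products of forms from different pieces tend to zero. So do the values of a form from one piece at the vortices of another, in the chosen coordinates. Thus the map sending a covector to the values of its trial form tends to the identity. By Lemma \ref{dual}, $(G^T)^{-1}$ is bounded above, up to $o(1)$, by the direct sum of the $G_j^{-1}$ and of $m'$ entries equal to $2\pi/4\pi=1/2$. Now take determinants.
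\end{proof}

\begin{lemma}\label{mass}
For every cap and every $p\in\CC$ we have $\int p^\kappa e^{-p\sigma}\,\dd\nu=1$.
\end{lemma}

\begin{proof}
Put $\sigma_k=\max(A_S-4\pi k,0)$ and
\[
H_k(\sigma)=e^{-p\sigma}\sum_{i\le k}\frac{(p\sigma)^i}{i!},\qquad H_{-1}=0 .
\]
By Lemma \ref{basic}(c), the measure ${\rm vol}_{k,\alpha}$ has mass $\sigma^k/k!$. If $\sigma_k>0$, the states of degree $k$ therefore contribute
\[
e^{-p\sigma_k}\frac{(p\sigma_k)^k}{k!}+\int_{\sigma_{k+1}}^{\sigma_k}p\,e^{-p\sigma}\frac{(p\sigma)^k}{k!}\,\dd\sigma=H_k(\sigma_{k+1})-H_{k-1}(\sigma_k).
\]
The sum telescopes to $H_k(0)=1$, where $k$ is the largest allowed degree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
Take a compact set of limit configurations that avoids the discarded null set. For large $T$ it is mapped injectively into ${\rm Sym}^N(X^T)$, and the vortices in the inner discs are unchanged. The Lebesgue measure of the coordinate $w_j/\sqrt T$ is $\dd\alpha_j\,\dd\theta_j$. Let $\Psi\ge0$ be a bounded function of the vortices in the inner discs. Apply Lemma \ref{det} and Fatou's lemma, and let the compact set grow. Integrating out the angles and the vortices of $S_0$, we obtain
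\begin{equation}\label{fatou}
Z_g(N,a)\liminf_{T\to\infty}\av\Psi_T\ge\int\Psi\,Z_g\Big(N-\sum\kappa_j,\,a-\sum\sigma_j\Big)\,\dd\nu_1\cdots\dd\nu_m .
\end{equation}
For $\Psi=1$ the right side is the coefficient of $p^N$ in
\[
e^{ap}(1+4\pi p)^g\prod_j\int p^{\kappa_j}e^{-p\sigma_j}\,\dd\nu_j .
\]
By Lemma \ref{mass} this is $Z_g(N,a)$. So \eqref{fatou} is an equality for constants. Applying it to $\sup|F|\pm F$ completes the proof.
\end{proof}

\begin{remark}
Lemma \ref{mass} is also an identity for rods of length $4\pi$ on a half-line. The point at distance $A_S$ from the end lies either between two rods, or inside a rod that it divides in the ratio $\alpha:1-\alpha$. The parabolic states play the part of the divided rod. For total volumes, the relation with hard rods is developed in \cite{EFN}.
\end{remark}

\section{Existence of the limit and decay of correlations}

Let $\nu^R$ be the measure $\nu$ for the cap of the Euclidean disc of radius $R$. By Lemma \ref{mass},
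\[
\av F_{R,p}=\int F\,p^\kappa e^{-p\sigma}\,\dd\nu^R
\]
is an expectation with respect to a probability measure. On the states of this cap $\kappa$ and $\sigma$ are $O(R^2)$, and an observable of order $l$ is $O(R^{2l})$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
Along a thermodynamic sequence, $a_i\to\infty$ and $N_i/a_i\to p$. In this regime \eqref{Z} gives
\[
Z_g(N,a)=\frac{a^N}{N!}\big((1+4\pi p)^g+o(1)\big).
\]
Hence, uniformly for bounded $\kappa$ and $\sigma$,
\begin{equation}\label{ratio}
Z_g(N_i-\kappa,a_i-\sigma)\,/\,Z_g(N_i,a_i)\ \longrightarrow\ p^\kappa e^{-p\sigma}.
\end{equation}
Let $F$ be an observable supported in $|z|\le r_0$, and fix $R\ge\max(R_0,r_0+10)$. For large $i$ the coordinate disc of radius $R$ is $\delta$-flat. By Lemma \ref{basic}(b) and (c), its measure $\nu$ converges to $\nu^R$ in total variation. Theorem \ref{screen} now gives
\begin{equation}\label{approx}
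\limsup_{i\to\infty}\big|\av F_{X_i}-\av F_{R,p}\big|\le CR\,e^{-\mu(R-r_0)}(C_0p)^l\,\|\nabla f\|_1 .
\end{equation}
The right side tends to zero as $R\to\infty$. So $\lim_i\av F_{X_i}$ and $\lim_R\av F_{R,p}$ both exist and are equal. The second limit does not involve the sequence. Call it $\av F_n$.

By Lemma \ref{ruelle}, the correlation functions of the finite gases are locally bounded by $(C_0N_i/a_i)^l$. The number of vortices in a bounded set therefore has uniformly bounded exponential moments. So the processes are tight, and every limit point has expectations $\av F_n$ and is determined by them. This proves convergence in law, and the bound on $\rho_l$.

Composing the coordinates with a translation or rotation gives another thermodynamic sequence, so $\PP_n$ is invariant. Its intensity is $n$, because on a flat torus $\rho_1=N/A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
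Put $L=\min|y_j-y_{j'}|$ and choose $\mu<1$ with $\mu>2\gamma$. For bounded $L$ the claim follows from H\"older's inequality. For large $L$, take the discs of radius $R=L/2-1$ about the points $y_j$. They are disjoint, and they are $\delta$-flat for large $i$. The product $\prod F_j^{y_j}$ is the observable defined by the tensor product of the translated test functions.

The limit in \eqref{ratio} is multiplicative in $(\kappa,\sigma)$, so as $i\to\infty$ the integral in \eqref{screen-eq} factorizes. Hence
\[
\Big|\Big\langle\prod_jF_j^{y_j}\Big\rangle_n-\prod_j\av{F_j}_{R,p}\Big|\le CR\,e^{-\mu R}.
\]
By \eqref{approx}, replacing each $\av{F_j}_{R,p}$ by $\av{F_j}_n$ makes an error of the same order. Finally $Re^{-\mu R}\le Ce^{-\gamma L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $p$ range over a compact interval in $(0,\infty)$, and put $h_R(p)=\av F_{R+1,p}-\av F_{R,p}$. By \eqref{approx}, $\|h_R\|_\infty\le Ce^{-R/2}$. Differentiating under the integral gives $\|h_R^{(j)}\|_\infty\le C_jR^{2j+2l}$. The interpolation inequality
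\[
\|h^{(j)}\|_\infty\le C_j\big(\|h\|_\infty^{1/2}\,\|h^{(2j)}\|_\infty^{1/2}+\|h\|_\infty\big)
\]
shows that the sum of the $h_R$ over large integers $R$ converges in every $C^j$. Hence $\av F_n$ is smooth in $p$, and so in $n$.
\end{proof}

\section{The gas near the Bradlow bound}

For a fixed number of vortices on a sphere, the rescaled $L^2$-metric tends to a Fubini--Study metric as the free area tends to zero. This was found by Baptista and Manton \cite{BM} and proved by Garc\'ia Lara and Speight \cite{GS}. In the infinite gas the free area is infinite at every density. But \eqref{approx} lets us replace the plane by a cap of small free area, where a quantitative form of their result holds.

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Let $p\to\infty$. Put $k=\lfloor(\log p)^4\rfloor$ and $R^2=4k+2$, and let $B=\{|z|<R\}$. For any observable $F$, the estimate \eqref{approx} gives $\av F_n-\av F_{R,p}\to0$.

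Consider the parabolic states of degree $k$. For these $\sigma=2\pi-4\pi\alpha$, and their probability is
\[
p^{k+1}\sigma^ke^{-p\sigma}\,\dd\sigma/k!,\qquad0<\sigma<2\pi .
\]
By Markov's inequality for the Gamma distribution, those with $\sigma\le p^{-1/2}$ have probability at least $1-(k+1)p^{-1/2}$. Since $F=O(k^l)$, all other states contribute $o(1)$. So assume that $\sigma\le p^{-1/2}$, and put $\varepsilon=R^2p^{-1/4}$.

Let $\Pi(z)=\prod_r(z-z_r)$. On $B$, equation \eqref{par} and Liouville's theorem give
\[
u=\log|\Pi|^2-\frac{|z|^2}4+{\rm const}+\frac1{2\pi}\int_B\log|z-z'|\,e^{u(z')} .
\]
We have $\int_Be^u=\sigma$ and $e^u\le1$, so $\|e^u\|_{L^2(B)}\le\sqrt\sigma$. The last term is thus $O(\varepsilon)$. With $\|\Pi\|^2=\int_B|\Pi|^2e^{-|z|^2/4}$, it follows that
\begin{equation}\label{weight}
e^u=(1+O(\varepsilon))\,\sigma\,|\Pi|^2e^{-|z|^2/4}/\|\Pi\|^2\qquad\text{on }B .
\end{equation}

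In \eqref{metric} write $\chi=\psi-\partial_v\Pi/\Pi$, with $\psi\in W^{1,2}$ on the sphere. Then
\[
\pi G(v,v)=\min_\psi\Big(\int|\nabla\psi|^2+\int_Be^u\,|\psi-\partial_v\Pi/\Pi|^2\Big).
\]
If $\psi_B$ is the mean of $\psi$ over $B$, the Sobolev--Poincar\'e inequality gives
\[
\int_Be^u|\psi-\psi_B|^2\le\sqrt\sigma\,\|\psi-\psi_B\|_{L^4(B)}^2\le C\varepsilon\int|\nabla\psi|^2 .
\]
By the triangle and Cauchy--Schwarz inequalities, restricting to constant $\psi$ changes the minimum by a factor of at most $1+C\varepsilon$. With \eqref{weight} we obtain
\[
G(v,v)=(1+O(\varepsilon))\,\frac\sigma\pi\,\min_{c\in\CC}\frac{\|\partial_v\Pi-c\,\Pi\|^2}{\|\Pi\|^2}.
\]
The minimum is the Fubini--Study metric of the norm $\|\cdot\|$ on polynomials of degree at most $k$. So the normalized measure ${\rm vol}_{k,\alpha}$ has density $1+O(k\varepsilon)$ with respect to the normalized Fubini--Study volume. The resulting error in the expectation of $F$ is $O(k^{l+1}\varepsilon)=o(1)$.

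The normalized Fubini--Study volume is the law of the zeros of $\sum_{j\le k}\xi_jz^j/\|z^j\|$. Here
\[
\|z^j\|^2=4\pi\,4^j\,j!\,\gamma_{j,k},\qquad\gamma_{j,k}=\frac1{j!}\int_0^{k+1/2}x^je^{-x}\,\dd x .
\]
The numbers $\gamma_{j,k}\le1$ are bounded below by a positive constant for $j\le k$, and tend to $1$ for fixed $j$. So these polynomials converge to a constant multiple of \eqref{gef}, locally uniformly and almost surely. By Hurwitz's theorem their zeros converge.

By Jensen's formula, the number of zeros in a fixed disc has an exponential moment that is bounded uniformly in $k$. Hence $\av F_n$ tends to the expectation of $F$ for the zeros of \eqref{gef}. That process is determined by these expectations, and convergence in law follows.
\end{proof}

\begin{remark}
Nazarov and Sodin \cite{NS} proved clustering for the zeros of \eqref{gef}. Theorem \ref{main} places that process at the dense end of a smooth family of exponentially clustering processes.
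\end{remark}

\end{document}
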